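\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Om{\Omega}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\cD{\mathcal D}
\def\wt{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title{The Bergman distance on smooth pseudoconvex domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smoothly bounded pseudoconvex domain $\Om\subset\C^2$ whose Bergman distance $d_B$, Kobayashi distance $d_K$ and boundary distance $\delta$ satisfy
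\[
\liminf_{p\to\partial\Om}\frac{d_B(p_*,p)}{\log(1/\delta(p))}=\liminf_{p\to\partial\Om}\frac{d_B(p_*,p)}{d_K(p_*,p)}=0,\qquad p_*\in\Om .
\]
This gives negative answers to a question of Diederich and Ohsawa, in the lowest possible dimension, and to a question of B.-Y. Chen.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the growth of the Bergman distance near the boundary of a pseudoconvex domain. Let $\Om\subset\C^n$ be a bounded domain with boundary distance $\delta$, and let $A^2(\Om)$ be its Bergman space. The Bergman kernel on the diagonal and the Bergman metric are given by
\begin{equation}\label{eq:def}
K_\Om(p)=\sup|f(p)|^2,\qquad b_\Om(p;V)=K_\Om(p)^{-1/2}\sup_{f(p)=0}|Vf(p)|,
\end{equation}
where $f$ runs over the unit ball of $A^2(\Om)$. We write $d_B$ for the distance induced by $b_\Om$ and $d_K$ for the Kobayashi distance, and we fix a point $p_*\in\Om$.

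Hyperconvex domains are Bergman complete \cite{BlPf98,Her99}. For pseudoconvex domains with $C^2$ boundary, Diederich and Ohsawa \cite{DiOh95} proved that $d_B(p_*,p)\ge c\log\log(1/\delta(p))$ near the boundary. They asked whether
\begin{equation}\label{eq:DO}
d_B(p_*,p)\ge c\log\frac1{\delta(p)}.
\end{equation}
This is true for smoothly bounded planar domains, for strongly pseudoconvex domains and for convex domains. B{\l}ocki \cite{Blo05} came close to \eqref{eq:DO} in general, with the estimate
\begin{equation}\label{eq:Blocki}
d_B(p_*,p)\ge c\,\frac{\log(1/\delta(p))}{\log\log(1/\delta(p))}.
\end{equation}
Chen \cite{Chen17} extended \eqref{eq:Blocki} to all domains of positive hyperconvexity index, and asked in \cite[Problem 3]{Chen17} whether such domains satisfy
\begin{equation}\label{eq:Chen}
d_B(p_*,p)\ge c\,d_K(p_*,p).
\end{equation}
On a smoothly bounded domain $d_K(p_*,p)\le\frac12\log(1/\delta(p))+C$, so there \eqref{eq:Chen} is weaker than \eqref{eq:DO}. Lower bounds on general hyperconvex domains were obtained recently by Chen and Xiong \cite{ChXi26}. In the negative direction, Diederich and Herbort \cite{DiHe00} showed that the Bergman metric need not dominate $|\partial\delta|/\delta$ at every point. That does not decide \eqref{eq:DO}, whose failure requires a loss at most scales along a single curve. For the Kobayashi distance, Edigarian \cite{Edi26} has found a smoothly bounded pseudoconvex domain in $\C^3$ which is not even complete.

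We shall prove that \eqref{eq:DO} and \eqref{eq:Chen} are both false, and that this happens already in dimension two.

\begin{theorem}\label{thm:main}
There exist a bounded domain $\Om\subset\C^2$ with $C^\infty$ boundary, a point $q_\infty\in\partial\Om$ and a sequence $p_\nu\in\Om$ tending to $q_\infty$, with the following properties:
\begin{enumerate}[(i)]
\item $\Om$ has a smooth plurisubharmonic defining function, which is strictly plurisubharmonic except at $q_\infty$.
\item $d_B(p_*,p_\nu)/d_K(p_*,p_\nu)\to0$.
\item $d_B(p_*,p_\nu)/\log(1/\delta(p_\nu))\to0$.
\end{enumerate}
\end{theorem}

Our starting point is the method used by Khanh, Liu and Thuc \cite{KLT18} for Toeplitz operators on the fat Hartogs triangles $\{|z_1|^k<|z_2|<1\}$. They locate a sublevel set of the pluricomplex Green function by mapping holomorphically to a model, and then obtain a lower bound from the Herbort--B{\l}ocki inequality. They also exploit the exceptional role of the single function $1/z_2$. Our model is the domain $\{\Re W>\log|\zeta|\}$ over an annulus $e^{-L}<|\zeta|<1$. It covers a piece of $\{|z_1|^k<|z_2|\}$ through $z_1=e^{-W/k}$, $z_2=1/\zeta$. In this model the function $1/\zeta$ dominates the kernel, and it allows us to divide the boundary distance by $L$ along a curve of bounded Bergman length.

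The difficulty is to make a smooth boundary in $\C^2$ imitate annuli of arbitrarily large modulus. We do so by placing in it Riemann surfaces of high genus, which square integrable holomorphic forms can hardly distinguish from planar domains. Several ingredients are classical. Perturbations by small multiples of regularised logarithms go back to Sibony \cite{Sib80}, and their effect through holonomy is central in the work of Christ and Fu \cite{ChFu05}. Schottky coverings, null sets for the Dirichlet integral and Sario's modular test come from the classification theory of Riemann surfaces \cite{AhBe50,AhSa60,SaNa70}.

The proof has three parts. The surfaces are built in \S2, Theorem~\ref{thm:surfaces}. In \S3, Propositions~\ref{prop:upper} and~\ref{prop:lower}, we estimate the two extremal problems in \eqref{eq:def} on the model. In \S4, Theorem~\ref{thm:step}, we transfer these estimates to a smooth domain, and Theorem~\ref{thm:main} follows by iteration. We also obtain the following consequence.

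\begin{corollary}\label{cor}
Let $\Om$ be the domain in Theorem~\ref{thm:main}. Then
\begin{enumerate}[(i)]
\item the Ricci curvature of the Bergman metric of $\Om$ is not bounded below; and
\item no constant multiple of the Bergman metric dominates the complete K\"ahler--Einstein metric of $\Om$.
\end{enumerate}
\end{corollary}

A smooth pseudoconvex domain in $\C^3$ whose Bergman metric has unbounded curvature is due to Herbort \cite{Her07}. Our construction gives no rate in Theorem~\ref{thm:main}, and we do not decide whether \eqref{eq:Blocki} is sharp in $\C^2$.

Below, $\lesssim$ and $\gtrsim$ involve absolute constants only, while the dependence of the constants in $O(\cdot)$ is stated where it is used. We put $\Delta_H=\{w\in\C:|w|<H\}$. Elements of $A^2$ are regarded as holomorphic forms of top degree, so that \eqref{eq:def} can be used in any local coordinates. From now on the dimension is two, and $n$ is an index.

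\section{Riemann surfaces in the boundary}

We begin with the class of domains in which the construction takes place. Fix a smooth convex function $\kappa$ on $\mathbb R$ with $\kappa=0$ on $(-\infty,0]$, $\kappa'>0$ on $(0,\infty)$ and $\kappa(x)=x-\frac12$ for $x\ge1$. Set $\kappa(-\infty)=0$. Let $B=B(0,4)\subset\C^2$, $p_*=(0,\frac12)$ and
\[
\rho_0(z)=-\Re z_2+\kappa(|z|^2-1).
\]
A function $\rho\in C^\infty(\overline B)$ is called \emph{admissible} if it is plurisubharmonic and $\|\rho-\rho_0\|_{C^2(\overline B)}<\eta_0$. Since $\rho_0$ is convex and $\rho_0(p_*)=-\frac12$, we can fix $\eta_0<\frac14$ so small that the sets $\Om_\rho=\{\rho<0\}\Subset B$ are smoothly bounded domains satisfying a uniform exterior ball condition. A \emph{flat point} of $\rho$ is a point of $\partial\Om_\rho$ near which $\rho$ is pluriharmonic. The origin is a flat point of $\rho_0$.

Let $X$ be a connected open Riemann surface and let $Q\subset X$ be a nonempty compact set. A \emph{chart for $\rho$ over $X$, flat on $Q$}, is a holomorphic embedding $\Phi:X\times\Delta_H\to B$ such that
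\begin{equation}\label{eq:chart}
\rho\circ\Phi(y,w)=-\Re w+\theta(y,w),
\end{equation}
where $\theta\ge0$ has the following properties. Its zero set $Z$ is compact and contains a neighbourhood of $Q\times\{0\}$. It is strictly plurisubharmonic outside $Z$, and it is bounded away from zero outside every neighbourhood of $Z$. We usually omit $\Phi$ from the notation.

With each chart we fix $\chi\in C_c^\infty(X\times\Delta_H)$ such that $0\le\chi\le1$ and $\chi=1$ near $Z$. Since $\rho$ is strictly plurisubharmonic on the closure of $\{0<\chi<1\}$, we have the following principle:
\begin{equation}\label{eq:perturb}
\text{$\rho+\chi g$ is admissible if $g$ is smooth, plurisubharmonic and $C^2$-small on $\operatorname{supp}\chi$.}
\end{equation}

A compact subset $Q$ of an open Riemann surface $Y$ is \emph{Runge} if $Y\setminus Q$ has no relatively compact component, or equivalently, if $Q$ is $\mathcal O(Y)$-convex. We call a connected open surface $Y$ \emph{realisable} if the following holds. Let $\rho$ be an admissible function with a chart $\Phi$ over any surface. Let $Q\subset Y$ be a nonempty Runge set, and let $Y'$ be a domain with $Q\subset Y'\Subset Y$. Then $\rho$ can be approximated in $C^\infty(\overline B)$ by admissible functions $\rho'\ge\rho$ which have a chart over $Y'$, flat on $Q$. Moreover, the image of this chart and the support of $\rho'-\rho$ lie in the image of $\Phi$.

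Recall finally that $Y$ is \emph{parabolic} if, for each compact set, there are functions $\lambda\in C^\infty_c(Y)$ which equal $1$ on that set and have $\|d\lambda\|_{L^2}$ arbitrarily small. This section is devoted to the next theorem.

\begin{theorem}\label{thm:surfaces}
There are finite families $\cD_n$, $n\ge1$, of smoothly bounded Jordan domains in $\C$, called the discs of level $n$, with the following properties. Discs of the same level have disjoint closures, and each disc of level $n+1$ is relatively compact in one of level $n$. The compact set $E=\bigcap_n\bigcup_{D\in\cD_n}D$ meets every disc and has at least three points. Moreover:
\begin{enumerate}[(i)]
\item $E$ can be enclosed by finitely many smooth Jordan curves with disjoint closed interiors, such that the sum of the squares of their lengths is arbitrarily small. The total area and the largest diameter of the discs of level $n$ tend to zero.
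\item For each $n$ there is $n'>n$ with the following property. If $D\in\cD_n$ and $F\in C^\infty(\overline D)$, then some $F^\flat\in C^\infty(\overline D)$ equals $F$ near $\partial D$, is constant near the closure of each disc of level $n'$ in $D$, and satisfies
\[
\|d(F-F^\flat)\|_{L^2(D)}\lesssim\|dF\|_{L^2(D)}.
\]
\item For each $n$ there is a parabolic realisable surface $Y_n$ which is obtained from the Riemann sphere by replacing every $D\in\cD_n$ with a connected noncompact surface whose border is $\partial D$.
\end{enumerate}
\end{theorem}

The surface replacing $D$ will be called the \emph{cap} over $D$. All our realisable surfaces come from the following proposition.

\begin{proposition}\label{prop:real}
The plane $\C$ is realisable. If $Y$ is realisable, $P\in\mathcal O(Y)$, and
\[
Y_P=\{(y,u)\in Y\times\C:e^u=P(y)\}
\]
is nonempty and connected, then $Y_P$ is realisable.
\end{proposition}

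\begin{proof}
Let $Q$ be a holomorphically convex compact set in a Stein manifold, and let $U$ be a neighbourhood of $Q$. By \cite[Theorem 5.1.6]{Hor90}, some smooth strictly plurisubharmonic exhaustion is negative on $Q$ and positive outside $U$. Its composition $\Theta$ with $\kappa$ is a plurisubharmonic exhaustion whose zero set is a compact neighbourhood of $Q$ in $U$. Elsewhere $\Theta$ is positive and strictly plurisubharmonic. We call $\Theta$ a barrier for $(Q,U)$.

Let $\rho$ have a chart over $X$, and let $Q\subset Y'\Subset\C$ with $Q$ Runge. By a dilation, place $Y'$ in a small coordinate disc of $X$ in such a way that $Y'\times\Delta_{H'}\subset Z$ for some $H'>0$. Then $Q$ is Runge in $X$. Let $\Theta$ be a barrier for $(Q\times\{0\},Y'\times\Delta_{H'})$ in $X\times\C$. For small $\eps>0$, the function $\rho+\eps\chi\Theta$ is admissible by \eqref{eq:perturb}, and $Y'\times\Delta_{H'}$ is the required chart.

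Now let $Q\subset Y'\Subset Y_P$ with $Q$ Runge, and let $\pi:Y_P\to Y$ be the projection. Multiplying $P$ by a constant does not change $Y_P$ up to isomorphism, so we may assume that $\log|P|\ge1$ on $\pi(\overline{Y'})$. Since $Y$ is realisable, we may also assume that $\rho$ has a chart over a domain in $Y$, flat on a compact set containing $\pi(\overline{Y'})$. The function $\varphi=\kappa(\log|P|)+\frac12$ is smooth, positive and subharmonic, and it equals $\log|P|$ on $\pi(\overline{Y'})$. For small $\eps$, the map
\[
\Phi':Y'\times\Delta_\eps\longrightarrow Y\times\C,\qquad ((y,u),v)\longmapsto(y,\eps u+v),
\]
takes values in $Z$. It is injective, because two values of $u$ over the same point differ by a multiple of $2\pi i$. Furthermore,
\[
(\rho+\eps\chi\varphi)\circ\Phi'=-\Re v .
\]
The set $\Phi'(Q\times\{0\})$ is Runge in the closed submanifold $\{e^{w/\eps}=P(y)\}\cong Y_P$ of $Y\times\C$. By Cartan's extension theorem, it is holomorphically convex in $Y\times\C$. Let $\Theta$ be a barrier for this set and the image of $\Phi'$. For small $\eps'>0$, the function $\rho+\chi(\eps\varphi+\eps'\Theta)$ is admissible and has $\Phi'$ as a chart, flat on $Q$.
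\end{proof}

On an open Riemann surface, every class in $H^1(Y,\Z)$ is the winding class of a holomorphic function without zeros. Hence every connected infinite cyclic covering of a realisable surface is realisable.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
We start from the surface
\[
S=\{(y,u)\in\C^2:e^u=y^2-1\},
\]
which is realisable by Proposition~\ref{prop:real}. The function $x=u/(2\pi i)$ exhibits $S$ as a double covering of $\C$, branched over $\frac12+\Z$. Pulling back cutoff functions from $\C$, we see that $S$ is parabolic.

For $k\ge1$, the annulus $\{k-\frac14\le|x|\le k+\frac14\}$ surrounds $2k$ branch points. It therefore lifts to two annuli, which we call collars. Each is conformally a cylinder $[0,\mu]\times\mathbb R/\Z$ with $\mu_k\le\mu\le1$, where $\mu_k=1/(4\pi k)$. By the Riemann--Hurwitz formula, the collars cut $S$ into an annulus and a sequence of spheres with four holes. The dual graph $\mathcal G$ has vertices $0,1,2,\dots$, with two edges between any two consecutive vertices. A covering graph $\mathcal G'$ of $\mathcal G$ determines an unramified covering $S(\mathcal G')$ of $S$, made of copies of the pieces and of the collars.

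Let $\mathcal T$ be the universal covering tree of $\mathcal G$, rooted at a vertex over $0$. The surface $S(\mathcal T)$ is planar. By Koebe's theorem \cite{AhSa60}, we may regard it as a domain in the Riemann sphere, with $\infty$ in the root piece. An edge $e$ has level $n$ if its far endpoint is at distance $n$ from the root. Its collar $A_e$ then has modulus at least $\mu_n$. Let $D_e$ be the bounded Jordan domain enclosed by the outer boundary of $A_e$, and let $\cD_n$ consist of the $D_e$ with $e$ of level $n$. The nesting properties are clear, and $E$ is the complement of $S(\mathcal T)$. Every edge has descendants of all higher levels, so $E$ meets every disc, and there are six discs of level two.

To prove $(i)$, let $a_n$ be the total area of the collars of level $n$. By the length--area inequality, each such collar contains a core circle whose squared length is at most $\operatorname{area}(A_e)/\mu_n$. These circles enclose all discs of level $n+1$, and their squared lengths sum to at most $a_n/\mu_n$. Since $\sum a_n<\infty$ and $\sum\mu_n=\infty$, we have $\liminf a_n/\mu_n=0$. Together with the nesting, this gives $(i)$.

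To prove $(ii)$, choose $n'$ and numbers $t_k\in[0,\mu_k]$, $n\le k<n'$, with sum $1$. Let $e$ be an edge of such a level $k$, with $D_e\subset D$. Take $\chi_e\in C_c^\infty(D_e)$ with $0\le\chi_e\le1$, with $\chi_e=1$ on $D_e\setminus A_e$, and with $|\nabla\chi_e|\le2/\mu_k$ in the cylinder coordinates of $A_e$. Let $c_e$ be the mean of $F$ over this cylinder, and put
\[
F^\flat=F-\sum_{k}t_k\sum_{e\text{ of level }k}\chi_e\,(F-c_e).
\]
Near a closed disc of level $n'$, exactly one $\chi_e$ of each level equals $1$ and the others vanish. Hence $F^\flat$ is constant there. We have
\[
d(F-F^\flat)=\Big(\sum_{k,e}t_k\chi_e\Big)dF+\sum_{k,e}t_k(F-c_e)\,d\chi_e .
\]
The coefficient of $dF$ lies in $[0,1]$. The other terms are supported in disjoint collars, and $t_k|\nabla\chi_e|\le2$. The Poincar\'e inequality on cylinders of height at most $1$ now gives $(ii)$.

For $(iii)$ we use the following operation. Let $\mathcal G'$ be a connected covering of $\mathcal G$, and let $e$ be an edge of $\mathcal G'$ which is not a bridge. Take copies of $\mathcal G'\setminus e$ indexed by $\Z$, and join them in a chain by copies of $e$. The result $\mathcal G''$ is a connected infinite cyclic covering of $\mathcal G'$, in which all lifts of $e$ are bridges. The lifts of any bridge of $\mathcal G'$ are bridges too, because the side of that bridge which does not contain $e$ lifts isomorphically. If $S(\mathcal G')$ is realisable, then so is $S(\mathcal G'')$.

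The operation also preserves parabolicity. Indeed, there is a smooth function $\ell$ on $S(\mathcal G'')$ which increases by $1$ under the deck transformation, and whose differential is supported over the collar of $e$. Let $\lambda\in C^\infty_c(S(\mathcal G'))$ equal $1$ on this collar and on a given compact set, and let $a\in C_c^\infty(\mathbb R)$ equal $1$ on $[-1,1]$. The function $\lambda\,a(\ell/R)$ has compact support in $S(\mathcal G'')$. Its Dirichlet integral is at most $C(R\|d\lambda\|^2+R^{-1})$, with $C$ independent of $\lambda$ and $R\ge1$. This is small if we choose first $R$ and then $\lambda$.

Now list the edges of $\mathcal T$ of level at most $n$. Starting from $\mathcal G$, apply the operation successively to the image of each listed edge, unless that image is already a bridge. We obtain a covering $\mathcal G_n$ in which all the images are bridges, and $Y_n=S(\mathcal G_n)$ is parabolic and realisable. The subtree formed by the listed edges maps locally injectively to a tree, so it embeds in $\mathcal G_n$. The parts of $\mathcal G_n$ beyond different edges of level $n$ are disjoint, as otherwise a cycle would pass through a bridge. Each of these parts is infinite, because every vertex over $k$ has two edges leading to vertices over $k+1$. These parts give the caps.
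\end{proof}

\section{Estimates on the model}

We first fix the setting. Send three points of $E$ to $0,1,\infty$ by a M\"obius map, and write the new coordinate as $e^{2\pi i\zeta}$. The sphere minus two points of $E$ becomes the cylinder $\C/\Z$, and the point $\zeta=0$ belongs to $E$. The lifts of $E$ and of the discs to the $\zeta$-plane keep their names. Throughout this section $L$ is a large number and $r=e^{-L}$.

Since $E$ is totally disconnected, every annulus contains a smooth essential Jordan curve which avoids $E$. Let $\Sigma\subset\C/\Z$ be the domain bounded by three such curves, lying in
\[
\{2<\Im\zeta<3\},\qquad\{-3<\Im\zeta<-2\},\qquad\{r<|\zeta|<2r\}.
\]
Its lift $\wt\Sigma\subset\C$ is a strip with a small hole around each integer. Let $A\Subset\wt\Sigma$ be the doubly connected domain bounded by two further such curves, lying in $\{2r<|\zeta|<3r\}$ and $\{\frac34<|\zeta|<\frac45\}$. We only consider levels $n$ so large that no closed disc of level $n$ meets any of these five curves.

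We shall travel along the following path.

\begin{lemma}\label{lem:path}
There are points $\zeta_0,\zeta_1$ with $|\zeta_0-\frac12|\le3L^{-3}$ and $|\zeta_1|\le3L^{-3}$, and a piecewise smooth path $\Gamma\subset\{L^{-4}\le|\zeta|\le\frac23\}\setminus E$ from $\zeta_0-1$ through $\zeta_1$ to $\zeta_0$, such that
\begin{equation}\label{eq:path}
\int_\Gamma\Big(1+\min\Big\{\frac1\tau,\frac{\tau}{|\zeta|^2}\Big\}\Big)|d\zeta|\lesssim1\qquad\text{for all }\tau\ge L^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:surfaces}$(i)$, we can enclose $E\cap\{|\Im\zeta|\le1\}$ in the cylinder by Jordan curves with disjoint closed interiors, whose lengths satisfy $\sum\ell_k^2<L^{-8}$. Consider the total length of those curves which meet the circle $\Im\zeta=b$. Its mean over $b\in[L^{-3},2L^{-3}]$ is at most $L^3\sum\ell_k^2$. Fix $b$ for which it is less than $L^{-5}$.

Choose $\zeta_0$ on the line $\Im\zeta=b$, outside the closed interiors, with $|\Re\zeta_0-\frac12|\le L^{-5}$. Follow the line from $\zeta_0-1$ to $\zeta_0$. On meeting one of the curves, follow that curve to its last point on the line. Let $\zeta_1$ be a point of the resulting path with real part zero. The straight pieces contribute at most $6$ to \eqref{eq:path}, because $|\zeta|\ge|\Re\zeta|$. The detours contribute at most $2L^{-5}(1+L^{3/2})$.
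\end{proof}

The model domain is
\[
M=\{(\zeta,W)\in A\times\C:\Re W>\log|\zeta|,\ |W|<5L\}.
\]
Let $M_n$ be the part of $M$ where $\zeta$ lies outside the closed discs of level $n$. A \emph{box} is a pair $(D,\Delta)$, consisting of a disc $D\Subset A$ of some level and a round disc $\Delta\subset\C$, together with a branch of $\log\zeta$ on $\overline D$, such that $(\zeta,\xi+\log\zeta)\in M$ for $\zeta\in\overline D$ and $\xi\in\Delta$. Let $\mathcal F_n$ be the set of $f\in A^2(M_n)$ with $\|f\|\le1$ such that
\begin{equation}\label{eq:periods}
\int_\Delta\Big|\int_{\partial D}f(\zeta,\xi+\log\zeta)\,d\zeta\Big|^2dV(\xi)\le\frac1n
\end{equation}
for every box in which $D$ has level less than $n$.

The first estimate concerns the supremum in the definition of the Bergman metric.

\begin{proposition}\label{prop:upper}
Let $n$ be sufficiently large, depending on $L$. If $f\in\mathcal F_n$ vanishes at a point $(\zeta,T)\in\Gamma\times[1,2L]$, then at this point
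\begin{equation}\label{eq:upper}
|\partial_\zeta f|\lesssim\frac1T+\min\Big\{\frac{1}{T|\zeta|},\frac{L^{-3/2}}{|\zeta|^2}\Big\},\qquad|\partial_Wf|\lesssim1+\frac{L^{-5/2}}{|\zeta|}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:remove} below, it is enough to prove \eqref{eq:upper} for $f\in A^2(M)$ with $\|f\|\le1$ and $|f(\zeta,T)|\le1/L$. Write $f=a(W)/\zeta+f_1$, where $a(W)$ is the coefficient of $1/\zeta$ in the Laurent series of $f$.

For $\Re W>-L/2$ and $|W|<5L$, the slice of $M$ contains the annulus $3r<|\zeta|<e^{-L/2}$. By orthogonality, the integral of $|a|^2$ over these $W$ is $\lesssim1/L$. The Cauchy estimates on the disc $|W-T|<L/2$ give
\[
|a(T)|\lesssim L^{-3/2},\qquad|a'(T)|\lesssim L^{-5/2}.
\]
Next, $M$ contains the product of the annulus $3r<|\zeta|<\frac34$ and the disc $|W-T|<T$. Hence the $L^2$ norms of $f(\cdot,T)$ and $\partial_Wf(\cdot,T)$ on this annulus are $\lesssim1/T$. For a holomorphic function of norm one on the annulus, the part of the Laurent series with nonnegative powers is $\lesssim1$ on $|\zeta|\le\frac23$, and so is its derivative. The part with powers at most $-2$, and its derivative, are $\lesssim rL^{12}\lesssim1$ on $|\zeta|\ge L^{-4}$. Therefore
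\[
|f_1|+|\partial_\zeta f_1|+|\partial_Wf_1|\lesssim1/T\qquad\text{at }(\zeta,T).
\]
Since $|f(\zeta,T)|\le1/L\le2/T$, we also have $|a(T)|\lesssim|\zeta|/T$. Differentiating $a/\zeta+f_1$ now gives \eqref{eq:upper}.
\end{proof}

It remains to justify the first sentence of this proof.

\begin{lemma}\label{lem:remove}
Let $n$ be sufficiently large, depending on $L$. For each $f\in\mathcal F_n$ there is $f^*\in A^2(M)$ with $\|f^*\|\le1$, such that $f-f^*$ and its first derivatives are bounded by $1/L$ on $\Gamma\times[1,2L]$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $f_n$ for infinitely many $n$. A subsequence converges locally uniformly on $M\setminus(E\times\C)$ to a holomorphic function $f$ with $\|f\|\le1$. For this function the left side of \eqref{eq:periods} vanishes for every box. Since $E$ has area zero, we get a contradiction once we show that $f$ extends holomorphically to $M$.

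Each point of $M$ over $E$ is covered by a box $(D,\Delta)$. For almost every $\xi\in\Delta$, the function $F(\zeta)=f(\zeta,\xi+\log\zeta)$ belongs to $L^2(D)$. Its integral over the boundary of every disc of higher level in $D$ is zero. Let $g\in C_c^\infty(D)$, and let $g_k$ be obtained by applying Theorem~\ref{thm:surfaces}$(ii)$ to $g$ in all discs of a high level $k$ in $D$. Then $g_k\in C^\infty_c(D)$ is constant on each disc of level $k'$. Stokes' theorem on the complement of these discs gives
\[
\int_Ddg_k\wedge F\,d\zeta=0 .
\]
By Theorem~\ref{thm:surfaces}$(i)$ and $(ii)$, $dg_k\to dg$ in $L^2$. Thus $\bar\partial F=0$ on $D$ in the sense of distributions, and $F$ equals its Cauchy integral over $\partial D$. This integral is holomorphic in $(\zeta,\xi)\in D\times\Delta$, and it provides the extension.
\end{proof}

The second estimate will give a lower bound for the kernel. By Tietze's theorem there is a continuous map $\sigma$ from $Y_n$ to the sphere, which is the identity outside the caps and sends the cap over $D$ into $\overline D$. Put $X=\sigma^{-1}(\Sigma)$. Let $\pi:\wt X\to X$ be the infinite cyclic covering induced by $\wt\Sigma\to\Sigma$, and denote the lifted map $\wt X\to\wt\Sigma$ again by $\sigma$. Thus $\wt X$ is $\wt\Sigma$ with its discs of level $n$ replaced by caps.

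For a loop $\gamma$ in $\wt X$ and $k\in\Z$, let $I_k(\gamma)$ be the winding number of $\sigma\circ\gamma$ around $k$. Given real numbers $(a_k)_{k\in\Z}$, a \emph{twisted form} is a multivalued form which is multiplied by $\exp(-2\pi i\sum_ka_kI_k(\gamma))$ along each loop $\gamma$. Its modulus and its $L^2$ norm are well defined.

\begin{proposition}\label{prop:lower}
Let $n$ be sufficiently large, depending only on $L$. Suppose that either $l=0$ and $0<t\le\frac12$, or $l=1$ and $0<t\le\frac1L$. Then for every sequence $(a_k)$ with $a_0=t$, there is a holomorphic twisted $1$-form $\omega'$ on $\wt X$ such that
\[
\|\omega'\|^2\lesssim L^{l}\qquad\text{and}\qquad|\omega'/d\zeta|\gtrsim|\zeta|^{-t-l}\quad\text{on }\Gamma .
\]
\end{proposition}

\begin{proof}
The function $B_k(\zeta)=\tanh(\pi(\zeta-k)/12)$ maps the strip $|\Im\zeta|<3$ conformally onto the unit disc. Choose $c_k\in[0,1)$ with $c_k+a_k\in\Z$. The series $\sum_{k\ne0}c_k\log|B_k|$ defines a harmonic function on $\wt\Sigma$. It is nonpositive, and it is bounded below by an absolute constant for $|\zeta|\le\frac23$. Let $h$ be a multivalued holomorphic function with this real part, and put
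\[
\omega=e^{h(\zeta)-\zeta^2}\zeta^{-t-l}\,d\zeta .
\]
This form on $\wt\Sigma$ has the required multipliers. Since $|\zeta|>e^{-L}$ on $\wt\Sigma$, it also satisfies both required estimates.

To move $\omega$ to $\wt X$, take a high level $n_0$. On each disc of level $n_0$ in $\wt\Sigma$, write a branch of $\omega$ as $dF$ and replace it by $dF^\flat$. We get a smooth closed twisted form $\alpha$, which vanishes near the closed discs of level $n_0'$. By Theorem~\ref{thm:surfaces} and the decay of $e^{-\zeta^2}$, the number $\vartheta=\|\alpha-\omega\|$ tends to zero as $n_0\to\infty$, uniformly in $t$, $l$ and $(a_k)$. For $n\ge n_0'$, extend $\alpha$ by zero over the caps. It is then a closed twisted form on $\wt X$ with $\|\alpha^{0,1}\|\le\vartheta$.

Let $\alpha_0$ be the orthogonal projection of $\alpha$ onto the closure of the space of forms $dg$, where $g$ is a smooth twisted function with compact support. By Stokes' theorem, $\|\alpha_0^{1,0}\|=\|\alpha_0^{0,1}\|$. The form $\alpha-\alpha_0$ is closed and co-closed. Hence its $(1,0)$ part $\omega'$ is holomorphic and its $(0,1)$ part is antiholomorphic. The latter is orthogonal to $\alpha_0^{0,1}$, so
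\[
\|\omega'-\alpha^{1,0}\|=\|\alpha_0^{0,1}\|\le\|\alpha^{0,1}\|\le\vartheta .
\]
In particular $\|\omega'\|\le\|\omega\|+2\vartheta$. For large $n_0$ we have $\alpha=\omega$ on a fixed neighbourhood of $\Gamma$. By the mean value inequality, $\omega'-\omega$ is uniformly small on $\Gamma$ when $\vartheta$ is small. This proves the proposition.
\end{proof}

\section{Estimates of the distances}

We now pass from the model to a smooth domain by means of the pluricomplex Green function, as in \cite[\S3]{KLT18}. The Green function $G(\cdot,p)$ of $\Om$ is the supremum of the negative plurisubharmonic functions which are at most $\log|\cdot-p|+C$ near $p$. We use the Herbort--B{\l}ocki inequality in the following form, due to Herbort \cite{Her99} and Chen \cite{Chen99}; see also \cite[\S2]{Chen17}, and \cite{Blo14} for sharp constants.

\begin{proposition}\label{prop:HB}
If $\Om\subset\C^2$ is a bounded pseudoconvex domain and $p\in\Om$, then
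\[
K_\Om(p)\gtrsim K_{\{G(\cdot,p)<-1\}}(p).
\]
\end{proposition}

A holomorphic map to a half-plane, defined only locally, is enough to locate the sublevel set.

\begin{lemma}\label{lem:green}
Let $\Om\subset\C^2$ be a bounded domain, let $U\subset\C^2$ be open, and let $F\in\mathcal O(U)$ have no critical points. Assume that $\Re F>0$ on $\Om\cap U$, and that $\Re F\ge1$ on $\Om\cap U$ outside a compact subset of $U$. If $p\in\Om\cap U$ and $\Re F(p)\le\frac1{40}$, then $\{G(\cdot,p)<-1\}\subset U$.
\end{lemma}

\begin{proof}
On $\Om\cap U$ put
\[
g=\log\left|\frac{F-F(p)}{F+\overline{F(p)}}\right|<0,\qquad g_1=g-2\Re F .
\]
Where $g\le-\frac12$ we have $\Re F\le5\Re F(p)\le\frac18$. Hence $g_1>-1$ on $\{g=-\frac12\}$, whereas $g>-\frac12$ and $g_1<-2$ where $\Re F\ge1$. Consider the function which equals $g_1$ on $\{g\le-\frac12\}$, equals $\max\{g_1,-1\}$ on the rest of $\Om\cap U$, and equals $-1$ on $\Om\setminus U$. It is negative and plurisubharmonic on $\Om$, and it is a competitor for $G(\cdot,p)$.
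\end{proof}

We need two more standard facts. First, the Ohsawa--Takegoshi theorem \cite{OhTa87} and the uniform exterior ball condition give
\begin{equation}\label{eq:OT}
K_{\Om_\rho}\gtrsim\delta^{-2}\qquad\text{for all admissible }\rho .
\end{equation}
Second, suppose that admissible functions $\rho'\ge\rho$ tend uniformly to an admissible $\rho$. The domains $\Om_{\rho'}\subset\Om_\rho$ eventually contain each compact subset of $\Om_\rho$. By Ramadanov's theorem (see \cite{JaPf13}),
\begin{equation}\label{eq:stable}
b_{\Om_{\rho'}}\longrightarrow b_{\Om_\rho}\quad\text{locally uniformly on }\Om_\rho .
\end{equation}

The next theorem is one step of the construction.

\begin{theorem}\label{thm:step}
Let $\rho$ be admissible with a flat point $q$, and let $m\ge2$ and $\eta>0$. Then there is an admissible $\rho'\ge\rho$ such that:
\begin{enumerate}[(i)]
\item $\|\rho'-\rho\|_{C^m(\overline B)}<\eta$, and $\rho'-\rho$ is strictly plurisubharmonic outside $B(q,\eta)$;
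\item $\rho'$ has a flat point in $B(q,\eta)$;
\item for some $p\in\Om_{\rho'}\cap B(q,\eta)$, the distances of $\Om_{\rho'}$ satisfy
\[
d_K(p_*,p)>1/\eta\qquad\text{and}\qquad d_B(p_*,p)<\eta\,d_K(p_*,p).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a large $L$; its size will depend only on $\eta$. Then fix $n$ so that Propositions~\ref{prop:upper} and~\ref{prop:lower} hold.

\medskip\noindent{\bf Step 1. The chart.}
Since $Y_n$ is parabolic, there is $\lambda\in C_c^\infty(Y_n)$ which equals $1$ outside the caps and satisfies $\|d\lambda\|^2\le c_0/n$. Here $c_0$ is a small absolute constant. Let $Q$ be the holomorphic hull in $Y_n$ of the compact set
\[
\operatorname{supp}\lambda\cap\pi(\sigma^{-1}(\overline A))\subset X .
\]
Each of the three components of $Y_n\setminus X$ contains a cap, and is therefore noncompact. Hence $Q\subset X$. Choose domains $X_1,X_2$ with $Q\subset X_1\Subset X_2\Subset X$, and let $\wt X_1,\wt X_2$ be their preimages in $\wt X$.

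In a small coordinate bidisc centred at $q$ and relatively compact in $B(q,\eta)$, we can write $\rho=-\Re w$. Add to $\rho$ a small positive multiple of $\kappa(|z-q|^2-r_0^2)$, with $r_0$ small. The bidisc becomes a chart, and the added function is strictly plurisubharmonic outside it. All further changes will be supported in this bidisc. Since $Y_n$ is realisable, after another small change we have a chart $X_1\times\Delta_H$, flat on $Q$. We denote the resulting function again by $\rho$. We use $\theta$ and $\chi$ as in \S2, and fix $H_0>0$ with $Q\times\Delta_{H_0}\subset Z$.

From now on $\eps$ is a small parameter, and
\[
s=\eps^{m+4},\qquad s_j=sL^{-j},\qquad N=\lfloor\eps^{-1/2}\rfloor .
\]
Constants in $O(\cdot)$ may depend on all the other data, but not on $\eps$ or $j$.

\medskip\noindent{\bf Step 2. Two functions on the covering.}
Choose $P\in\mathcal O(X)$ without zeros such that $\wt X\cong\{e^u=P\}$ and $|P|\ge1$ on $X_1$. We regard $u$ as a holomorphic function on $\wt X$.

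There is a smooth closed real $1$-form $\alpha$ on $\wt X$ with periods $2\pi I_0(\gamma)$. It is exact where $|\Re\sigma|>1$, so after subtracting an exact form we may assume that it vanishes where $|\Re\sigma|\ge2$. The surface $X$ carries a holomorphic $1$-form without zeros and a smooth strictly subharmonic function. Use their pullbacks as metric and as bounded weight on $\wt X_2$. H\"ormander's theorem then gives $g\in L^2(\wt X_2)$ with $\bar\partial g=-i\alpha^{0,1}$. The form $dg+i\alpha$ is holomorphic, so $\varphi=\Re g$ is harmonic and its conjugate has periods $2\pi I_0(\gamma)$. By interior estimates, $\varphi$ and each of its derivatives are bounded on $\wt X_1$. Add a constant so that $\varphi\ge0$ there.

Let $\varphi_j$ be the deck translate of $\varphi$ whose conjugate has periods $2\pi I_j(\gamma)$, and put
\[
\psi=\sum_{j\ge1}s_j\varphi_j\qquad\text{on }\wt X_1 .
\]
Then $\psi\ge0$ is harmonic, $\psi$ and its derivatives are $O(s)$, and the conjugate of $\psi$ has periods
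\begin{equation}\label{eq:psi}
2\pi\sum_{j\ge1}s_jI_j(\gamma).
\end{equation}

\medskip\noindent{\bf Step 3. The new domain.}
As in Proposition~\ref{prop:real}, the map $(y,v)\mapsto(\pi(y),\eps u(y)+v)$ is injective on
\[
U=\{(y,v)\in\wt X_1\times\Delta_\eps:|\eps u(y)+v|<H\}.
\]
We identify $U$ with its image in the chart. Take a smooth strictly plurisubharmonic function $g_0$ on $X_1\times\Delta_H$ with $0\le g_0\le1$, and define on the chart
\[
\Theta=\kappa\big(\log|Pe^{-w/\eps}-1|+g_0+4\big).
\]
This function is smooth and plurisubharmonic. On its support $|Pe^{-w/\eps}-1|\ge e^{-5}$, so its $C^m$ norm on $\operatorname{supp}\chi$ is $O(\eps^{-m})$. On $U$ we have $Pe^{-w/\eps}=e^{-v/\eps}$. Thus $\Theta=0$ for $|v|\le\eps/400$. For $\eps/2\le|v|<\eps$ we have $|e^{-v/\eps}-1|\ge\frac18$, so there $\Theta\ge\frac12$, and $\Theta$ has the same Levi form as $g_0$.

Let $\beta\in C_c^\infty(\Delta_1)$ satisfy $0\le\beta\le1$ and $\beta=1$ near $\overline\Delta_{1/2}$. We define
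\[
\rho'=\rho+\chi\cdot\big(\eps\log|P|+\eps^{m+1}\Theta+\beta(v/\eps)\psi(y)\big),
\]
where the last term is extended by zero outside $U$. The bracket is nonnegative, and its $C^m$ norm on $\operatorname{supp}\chi$ is $O(\eps)$. Its last term is pluriharmonic except where $\eps/2<|v|<\eps$. There its Levi form is $O(s\eps^{-2})=O(\eps^{m+2})$, which is absorbed by that of $\eps^{m+1}\Theta$. Hence the bracket is plurisubharmonic near $\operatorname{supp}\chi$. For small $\eps$, the function $\rho'$ is admissible by \eqref{eq:perturb}, and $(i)$ holds. Write $\Om'=\Om_{\rho'}$.

On $U$ we have $\rho'=-\Re v+\psi+\theta'$, where
\[
\theta'=\theta-\eps(1-\chi)\log|P|+\eps^{m+1}\chi\Theta-(1-\chi\beta)\psi .
\]
On the compact subset $\{\chi=1,\ |v|\le\eps/2\}$ of $U$, clearly $\theta'\ge0$. On the rest of $U$ we have $\theta'\ge\eps^{m+1}/4$. Indeed, $\theta$ is bounded away from zero where $\chi<1$, and $\Theta\ge\frac12$ where $|v|>\eps/2$. Consequently
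\begin{equation}\label{eq:outer}
\Om'\cap U\subset M^+:=\{(y,v)\in\wt X_1\times\C:\Re v>\psi(y)\}.
\end{equation}
Moreover, Lemma~\ref{lem:green} applies with $F=4\eps^{-m-1}v$. For small $\eps$ it gives
\begin{equation}\label{eq:local}
\{G(\cdot,z)<-1\}\subset U\qquad\text{whenever }z\in\Om'\cap U\text{ and }\Re v(z)\le\eps^{m+2}.
\end{equation}
In the other direction,
\begin{equation}\label{eq:inner}
\rho'=-\Re v+\psi(y)\qquad\text{if }\pi(y)\in Q,\quad|\eps u(y)|\le H_0/2,\quad|v|\le\eps/400 .
\end{equation}
Let $y_0\in\wt X$ be the point $\zeta=\zeta_0$. By \eqref{eq:inner}, $(y_0,\psi(y_0))$ is a flat point of $\rho'$. This proves $(ii)$.

\medskip\noindent{\bf Step 4. The curve.}
For $1\le j\le N$, let $A_j\subset\wt X_1$ be the domain $A+j$ with the closed discs of level $n$ removed. On $A_j$ we use the translated coordinate, again denoted by $\zeta$, which ranges in $A$. By \eqref{eq:psi},
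\[
\psi=s_j\log|\zeta|+\Re h_j\qquad\text{on }A_j,
\]
where $h_j$ is holomorphic, single valued, and unique up to an imaginary constant. Its oscillation on $A_j$ is $O(s)$. Put $W=(v-h_j)/s_j$. Then
\begin{equation}\label{eq:depth}
\Re v-\psi=s_j(\Re W-\log|\zeta|).
\end{equation}
Let $T_0=L(1-\log|\zeta_0|)+\log|\zeta_0-1|$, which lies in $[L,2L]$. In the coordinates $(\zeta,W)$, let $\gamma_j$ be the curve
\[
(\zeta_0-1,T_0)\longrightarrow(\zeta_1,T_0)\longrightarrow(\zeta_1,1)\longrightarrow(\zeta_0,1).
\]
Its first and last parts follow $\Gamma$ with $W$ constant, and its middle part is a segment.

The end of $\gamma_j$ and the beginning of $\gamma_{j+1}$ lie over the same point of $\wt X$. By \eqref{eq:depth} and the choice of $T_0$, they have the same value of $\Re v$. We choose the imaginary constants in the $h_j$ successively, so that $v$ is real at the beginning of $\gamma_1$ and consecutive curves join. Let $p_0$ be the beginning of $\gamma_1$, and let $p$ be the end of $\gamma_N$.

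The coordinate $v$ varies by $O(s)$ along each $\gamma_j$. Hence $h_j=O(Ns)$ on $A_j$. Also $\eps u=O(\eps N)$ there. By \eqref{eq:inner}, for small $\eps$ the coordinates $(\zeta,W)$ embed $M_n$ in $\Om'$ for every $j\le N$. In addition, \eqref{eq:local} applies at every point of every $\gamma_j$.

\medskip\noindent{\bf Step 5. The Bergman length of $\gamma_j$.}
Take a holomorphic $2$-form of norm at most one on $\Om'$, and write it on $M_n$ as $f\,d\zeta\wedge dW$. We claim that $f\in\mathcal F_n$.

Let $(D,\Delta)$ be a box with $D$ of level less than $n$. Let $R=\sigma^{-1}(\overline D+j)\subset\wt X$; this is a surface whose only border is $\partial D$. By \eqref{eq:psi}, $\psi$ is the real part of a single valued holomorphic function $\psi^c$ near $R\cap\wt X_1$. We normalise it to equal $h_j+s_j\log\zeta$ near $\partial D$. Put $\xi=(v-\psi^c)/s_j$, so that $\xi=W-\log\zeta$ near $\partial D$. The set $R_0=R\cap\operatorname{supp}(\lambda\circ\pi)$ is compact and lies over $Q$. On it $\psi^c=O(Ns)$ and $\eps u=O(\eps N)$. By \eqref{eq:inner}, the coordinates $(y,\xi)$ embed $R_0\times\Delta$ in $\Om'$. Write our form there as $F_\xi\wedge d\xi$, where $F_\xi$ is a holomorphic $1$-form in $y$. By Stokes' theorem,
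\[
\Big|\int_{\partial D}f(\zeta,\xi+\log\zeta)\,d\zeta\Big|=\Big|\int_{R_0}d(\lambda\circ\pi)\wedge F_\xi\Big|\lesssim\|d\lambda\|\,\|F_\xi\|_{L^2(R_0)} .
\]
Here we used that $\pi$ is injective on $R$. Squaring and integrating over $\Delta$ gives \eqref{eq:periods}, if $c_0$ is small. This proves the claim, so \eqref{eq:upper} is available.

We next bound the kernel from below at a point $z=(y,v)$ of $\gamma_j$ with coordinates $(\zeta,T)$. By Proposition~\ref{prop:HB}, \eqref{eq:local} and \eqref{eq:outer}, we have $K_{\Om'}(z)\gtrsim K_{M^+}(z)$. Put $\Psi=\psi/s_j$. Let $K_t$ be the reproducing kernel of the holomorphic $1$-forms on $\wt X_1$ with weight $e^{-2t\Psi}$. It depends continuously on $t$, because $\Psi$ is bounded. Plancherel's theorem in $\Im v$ gives the usual formula (compare \cite{Has98}), which in the coordinates $(\zeta,W)$ reads
\[
K_{M^+}(z)=\frac1\pi\int_0^\infty tK_t(y,y)e^{-2t\Re v/s_j}\,dt=\frac1\pi\int_0^\infty tK_t(y,y)e^{-2t\Psi(y)}|\zeta|^{2t}e^{-2tT}\,dt .
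\]
Let $\Psi^c$ be a multivalued holomorphic function with real part $\Psi$. By \eqref{eq:psi}, multiplication by $e^{t\Psi^c}$ makes a twisted form single valued if its exponents are $ts_k/s_j$ for $k\ge1$ and $0$ for $k\le0$. The exponent at $j$ is $t$. Proposition~\ref{prop:lower}, translated by $j$, therefore gives
\[
K_t(y,y)e^{-2t\Psi(y)}|\zeta|^{2t}\gtrsim
\begin{cases}1&\text{for }0<t\le\frac12,\\[2pt] L^{-1}|\zeta|^{-2}&\text{for }0<t\le\frac1L.\end{cases}
\]
Since $1\le T\le2L$, integration yields
\begin{equation}\label{eq:kernel}
K_{\Om'}(z)\gtrsim\frac1{T^2}+\frac1{L^3|\zeta|^2}.
\end{equation}

Now combine \eqref{eq:def}, \eqref{eq:upper} and \eqref{eq:kernel}. With $\tau=TL^{-3/2}$, we obtain
\[
b_{\Om'}(z;\partial_\zeta)\lesssim1+\min\Big\{\frac1\tau,\frac\tau{|\zeta|^2}\Big\},\qquad b_{\Om'}(z;\partial_W)\lesssim\frac1L+L^{3/2}|\zeta| .
\]
By \eqref{eq:path}, the first and last parts of $\gamma_j$ have length $\lesssim1$. So does the middle part, because $|\zeta_1|\le3L^{-3}$ and $T_0\le2L$. Hence there is an absolute constant $C_0$ such that
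\begin{equation}\label{eq:chain}
d_B(p_0,p)\le C_0N .
\end{equation}

\medskip\noindent{\bf Step 6. From $p_*$ to $p_0$.}
Fix a small coordinate disc $D_0\Subset A_1$ centred at $y_0$. Let $\psi^c=O(s)$ be holomorphic on $D_0$, with real part $\psi$, and real at $y_0$. On the part of the chart over $\pi(D_0)$, use the coordinates $y\in D_0$ and $\xi=w-\eps u(y)-\psi^c(y)$. Then $p_0=(y_0,x_0)$ with $x_0=s(1-\log|\zeta_0|)\ge s$.

For $0<x\le H_0/2$, the bidisc $D_0\times\{|\xi-x|<x/2\}$ lies in $\Om'$. If $x\le\eps/1000$, this follows from \eqref{eq:inner}. For larger $x$, note that $|Pe^{-w/\eps}|<1$ on the bidisc. Thus $\Theta\le6$ and $\rho'\le-x/2+O(\eps^{m+1})<0$ there.

By the Cauchy estimates, $|\partial_\xi f(y_0,x)|=O(x^{-2})$ for the coefficient $f$ of any form of norm at most one. The point $(y_0,0)$ is on $\partial\Om'$, so \eqref{eq:OT} gives $K_{\Om'}(y_0,x)^{-1/2}=O(x)$. Hence the segment $x_0\le x\le H_0/2$ has Bergman length $O(\log(1/\eps))$. As $\eps\to0$, its inner endpoint stays in a compact subset of $\Om_\rho$. By \eqref{eq:stable}, it stays at bounded Bergman distance from $p_*$. Together with \eqref{eq:chain}, this shows that for small $\eps$
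\begin{equation}\label{eq:dB}
d_B(p_*,p)\le C_0N+O(\log(1/\eps))\le2C_0N .
\end{equation}

\medskip\noindent{\bf Step 7. The Kobayashi distance.}
The function $\Lambda=\Re v-\psi$ is positive and pluriharmonic on $\Om'\cap U$. By the lower bounds for $\theta'$, the set $\mathcal N=\{z\in\Om'\cap U:\Lambda(z)\le s\}$ is closed in $\Om'$, and $\rho'\ge-s$ on it. In particular $p_*\notin\mathcal N$. By \eqref{eq:depth}, $\Lambda(p)\le2sL^{-N}$.

Let $\phi:\Delta_1\to\Om'$ be holomorphic with $\phi(0)=z\in\mathcal N$. Since $G(\phi(t),z)\le\log|t|$, \eqref{eq:local} shows that $\phi(\Delta_{1/e})\subset U$. Harnack's inequality gives $|\nabla(\Lambda\circ\phi)(0)|\le2e\Lambda(z)$. Thus the Kobayashi metric is at least $|d\log\Lambda|/(2e)$ on $\mathcal N$. Every curve from $p_*$ to $p$ has a final arc in $\mathcal N$ which starts on $\{\Lambda=s\}$. Since $d_K$ is the integrated form of the Kobayashi metric (Royden's theorem, see \cite{JaPf13}), for small $\eps$ we get
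\begin{equation}\label{eq:dK}
d_K(p_*,p)\ge\frac1{2e}\log\frac{L^N}2\ge\frac{N\log L}6 .
\end{equation}

If $L$ was chosen with $\log L>12C_0/\eta$, then \eqref{eq:dB} and \eqref{eq:dK} give $(iii)$ for small $\eps$. This completes the proof of Theorem~\ref{thm:step}.
\end{proof}

We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from $\rho_0$ and its flat point $q_0=0$. For $\nu\ge1$, apply Theorem~\ref{thm:step} to $\rho_{\nu-1}$ and $q_{\nu-1}$, with $m=\nu+1$ and some $\eta_\nu\le2^{-\nu}$. We get a function $\rho_\nu$, a flat point $q_\nu$ and a point $p_\nu$. Let $d_\nu>1/\eta_\nu$ be the Kobayashi distance from $p_*$ to $p_\nu$ in $\Om_{\rho_\nu}$. Fix a curve from $p_*$ to $p_\nu$ whose Bergman length in $\Om_{\rho_\nu}$ is less than $\eta_\nu d_\nu$.

By \eqref{eq:stable}, there is $\vartheta_\nu>0$ with the following property. Every smooth plurisubharmonic $\rho\ge\rho_\nu$ with $\|\rho-\rho_\nu\|_{C^2}\le\vartheta_\nu$ is admissible, the curve lies in $\Om_\rho$, and its Bergman length in $\Om_\rho$ is less than $\eta_\nu d_\nu$. We choose the later parameters so that $\sum_{\mu>\nu}\eta_\mu\le\vartheta_\nu$.

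Then $\rho_\nu$ increases, in $C^\infty(\overline B)$, to an admissible function $\rho$. Put $\Om=\Om_\rho$. The points $q_\nu$ and $p_\nu$ converge to a common limit $q_\infty$, and $\rho(q_\infty)=0$. At any other point, $\rho_\nu-\rho_{\nu-1}$ is strictly plurisubharmonic for all large $\nu$. This proves $(i)$. Since $\Om\subset\Om_{\rho_\nu}$, the distances of $\Om$ satisfy
\[
d_B(p_*,p_\nu)<\eta_\nu d_\nu\le\eta_\nu\,d_K(p_*,p_\nu),
\]
which gives $(ii)$. Finally, $(iii)$ follows from $(ii)$ and the bound $d_K(p_*,p)\le\frac12\log(1/\delta(p))+C$, which comes from the interior tangent balls.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Consider any complete K\"ahler metric on $\Om$ whose Ricci curvature is bounded below, and let $d$ be its distance from $p_*$. By the Laplacian comparison theorem, there is $a>0$ such that $\Delta d\le a$ on $\{d>1\}$ in the sense of distributions. Hence $e^{-ad}$ is subharmonic there, and so is the plurisubharmonic function $\rho$. For small $c>0$, the function $\rho+ce^{-ad}$ is nonpositive on $\{d=1\}$ and tends to zero at $\partial\Om$. By the maximum principle, $-\rho\ge ce^{-ad}$ on $\{d\ge1\}$. Thus $d\ge a^{-1}\log(1/\delta)-C$.

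By Theorem~\ref{thm:main}$(iii)$, no such metric is dominated by a multiple of the Bergman metric. Applying this to the Bergman metric itself, which is complete, gives $(i)$. Applying it to the K\"ahler--Einstein metric of Cheng and Yau \cite{ChYa80} gives $(ii)$.
\end{proof}

\end{document}
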